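# Hirota equations for the descendant theory of toric Calabi–Yau threefolds, and an obstruction for projective spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** Milanov proved Hirota equations of 2-Toda type for the equivariant total descendant potential of $\mathbb P^1$, and hoped to extend them to $\mathbb P^n$ and other toric manifolds. We prove Hirota equations of multi-component KP type for smooth toric Calabi–Yau threefolds with any number of compact divisors. We deduce the conjecture of Brini, Carlet, Romano and Rossi for smooth toric trees in all genera. Conversely, we show that for $n\ge2$ no linear substitution turns the equivariant potential of $\mathbb P^n$ into a KP tau function.

## 1. Introduction

### Previous results

The equivariant descendant potential of $\mathbb P^1$ is a 2-Toda tau function. This statement was formulated by Getzler [Ge], proved by Okounkov and Pandharipande [OP], and proved in Hirota form by Milanov [M]. The tau functions at different lattice sites are translates of one potential, so the equations constrain that potential alone. Milanov–Tseng [MT] and Johnson [J] extended the theorem to orbifold lines. In higher dimension the following is known.

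* For $\mathbb C^3$ with a Calabi–Yau torus action, KP integrability is due to Zhou [Z], Alexandrov [A] and Kramer [Kr].
* For open invariants of toric Calabi–Yau threefolds, multi-component KP integrability was predicted in [ADKMV]. By Deng–Zhou [DZ] and Wang–Yang–Zhou [WYZ1], the open partition function is a tau function if the toric graph is a tree, and is the zero-flux part of one in general. The other flux sectors were expressed through the partition function in [WYZ2], for graphs with one loop.
* Brini [B] conjectured that the descendant potential of the conifold with the anti-diagonal action is an Ablowitz–Ladik tau function. Brini–Carlet–Romano–Rossi [BCRR] extended the conjecture to toric trees and rational reductions of 2-Toda. Both papers verify it in genus at most one. For the anti-diagonal conifold, Xiong–Yu–Zhou [XYZ] recently proved a closely related all-genus equivalence with $\mathbb P^1$.
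* Alexandrov [A] showed that the rank-one Givental operators which come from the Heisenberg–Virasoro symmetries of KP are exactly those of Calabi–Yau triple Hodge integrals.

### What is new

**Theorem A** gives Hirota equations for the total descendant potential of a toric Calabi–Yau threefold, at an arbitrary descendant background and for any number of loops. As for $\mathbb P^1$, every charge and flux sector is an explicit translate of the one potential. The translations are by equivariant divisor classes. At zero background this overlaps with [DZ, WYZ1, WYZ2].

**Theorem B** proves the conjecture of [BCRR] in all genera for the smooth toric trees of every bidegree. We do not treat their orbifold models.

**Theorem C** shows that KP equations force a Calabi–Yau-type condition on the tangent weights. It allows an arbitrary linear substitution and assumes no relation with the Heisenberg–Virasoro group. So Milanov's theorem has no analogue of KP or Toda type for $\mathbb P^n$, $n\geq 2$. Bilinear equations of other types are not excluded.

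The proofs build on three known ideas. Summing residues on a mirror curve is the method of [M]. Changing the point and coordinate at which a KP tau function is expanded comes from [Ka, A, Kr, ABDKS]. Gluing fermions along edges comes from [ADKMV, DZ]. We do not use the three-leg vertex formula.

## 2. Statements

### 2.1 Hirota equations

Let $T=(T_{i,d})$, with $i$ in a finite set and $d\ge1$. Put
$$\Gamma_i^\pm(y)=\exp\Big(\pm\sum_d T_{i,d}y^{-d}\Big)\exp\Big(\mp\sum_d\frac{y^d}{d}\frac{\partial}{\partial T_{i,d}}\Big).$$
The second factor is the shift $T\mapsto T\mp[y]_i$. Write $1_i$ for the basis vectors and $|n|=\sum n_i$.

Consider series $\tau_n(T)$ indexed by integer vectors with $|n|=0$. For $|n|=1$, $|n'|=-1$ and $k=n-n'$, set
$$H_i(n,n')=\operatorname{Res}_{y=0}\,y^{-k_i}\,\big(\Gamma_i^+(y)\tau_{n-1_i}\big)(T)\,\big(\Gamma_i^-(y)\tau_{n'+1_i}\big)(T')\,dy .$$
The *$N$-component KP hierarchy* [KL] is the system
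$$\sum_{i=1}^N(-1)^{k_1+\dots+k_{i-1}}H_i(n,n')=0.\tag{1}$$
For $N=1$ this is KP. For $N=2$ it is the 2-Toda hierarchy for $(-1)^{s(s-1)/2}\tau_{(s,-s)}$ [UT]. Freezing some components gives the hierarchy for the others. Multiplying all $\tau_n$ by the exponential of one linear form in $T$ multiplies all $H_i$ by a common factor.

### 2.2 Toric data

Let $X$ be the toric threefold whose fan is the cone over a unimodular triangulation of a lattice polygon, not necessarily convex. Let $\mathbb T$ be the two-dimensional torus preserving the volume form, and let $K=\operatorname{Frac}H^*_{\mathbb T}(\mathrm{pt};\mathbb C)$.

The dual graph is planar and trivalent. Its vertices $v$ are the fixed points and its faces $D$ are the toric divisors. It has compact edges $e$ and noncompact *legs* $\ell=1,\dots,N$, which we number clockwise.

A *flag* $h$ is a half-edge, directed away from its vertex. Let $h^+$ and $h^-$ be the next and previous flags counterclockwise at that vertex, and let $w_h$ be the tangent weight. Then $w_h+w_{h^+}+w_{h^-}=0$.

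For a compact edge $e=\{h,h'\}$ we have $w_{h'}=-w_h$ and $w_{h'^-}=w_{h^+}-\delta w_h$, where $\delta$ and $-2-\delta$ are the degrees of the two normal line bundles. Give $e$ a Novikov variable $Q_e$ and put $q_e=(-1)^{\delta+1}Q_e$.

For a flag $h$ at $v$, with point class $[v]$, define
$$\Delta_v=w_hw_{h^+}w_{h^-},\qquad p_h=\frac{w_{h^-}-w_{h^+}}3,$$
$$C_{h,d}=\frac{\prod_{j=1}^{d-1}(d\,w_{h^+}/w_h+j)}{(d-1)!\,w_h},\qquad f_{h,d}(z)=\frac{C_{h,d}\,[v]}{w_h/d-z}.$$
Note that $[v]|_v=\Delta_v$ and $p_h-p_{h^+}=w_{h^-}$.

A *flow* is a collection of integers $n_h$ that sum to zero at each vertex and on each compact edge. Its *boundary* is $\partial n=(n_\ell)\in\mathbb Z^N$. By planarity, $n_h=M(\text{left of }h)-M(\text{right of }h)$ for an integer function $M$ on the faces, unique up to a constant. Since $\sum_D[D]=0$, we may put
$$c(n)=\sum_D M(D)[D]\in H^2_{\mathbb T}(X),\qquad\text{so that}\qquad c(n)|_v=\sum_{h\in v}n_hp_h .$$

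Choose one flag $h$ in each compact edge and write $n_e=n_h$. With invertible parameters $\theta_e$, set
$$\rho(n)=\prod_e\theta_e^{\,n_e}(-q_e)^{n_e(n_e-1)/2},$$
$$G_v(n,T)=-\Big(\sum_{h\in v}n_hp_h\Big)\sum_{h\in v,\,d}C_{h,d}T_{h,d}-\frac12\sum_{h,i\in v}\sum_{d,d'}\frac{\Delta_vC_{h,d}C_{i,d'}}{w_h/d+w_i/d'}\,T_{h,d}T_{i,d'} .$$
Let $G(n,T)$ be $\sum_vG_v(n,T)$ with the times of all compact edges set to zero.

The total descendant potential, with genus parameter $\epsilon^2=-\hbar^2$, is
$$\mathcal D(\mathbf t)=\exp\sum_{g,j,\mathbf d}\frac{(-\hbar^2)^{g-1}Q^{\mathbf d}}{j!}\,\langle \mathbf t(\psi),\dots,\mathbf t(\psi)\rangle_{g,j,\mathbf d}.$$
Here $\mathbf t(z)$ is a linear combination of elements of $H^*_{\mathbb T}(X)[z]$ with formal coefficients. The invariants, including those with insertions $f_{\ell,d}(\psi)$, are defined by virtual localization.

### 2.3 The main theorem

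**Theorem A.** *For $\alpha\in\mathbb Z^N$ with $|\alpha|=0$, put*
$$\tau_\alpha(T)=\sum_{\partial n=\alpha}\rho(n)\,e^{G(n,T)}\,\mathcal D\Big(\mathbf t+\hbar\,c(n)+\hbar\sum_{\ell,d}T_{\ell,d}f_{\ell,d}\Big).\tag{2}$$
*These series satisfy the $N$-component KP hierarchy (1), identically in $\mathbf t$ and $\theta$. The statement specializes to every one-dimensional subtorus on which no leg weight vanishes.*

The sum over flows converges in $K((\hbar))[\theta^{\pm1}][[Q,\mathbf t,T]]$. For example, for local $\mathbb P^2$,
$$\tau_0=\sum_{j\in\mathbb Z}\theta^j(-Q)^{3j(j-1)/2}e^{G}\,\mathcal D\Big(\mathbf t+j\hbar[\mathbb P^2]+\hbar\sum T_{\ell,d}f_{\ell,d}\Big).$$

Suppose every vertex carries a leg, as for local curves and local surfaces. Then the times $T$ detect all descendant invariants. Indeed, correlators of the insertions $[v]/(w_\ell/d-\psi)$ are rational in each $d$, so they are determined by their values at positive integers. Descendants at a vertex without a leg enter (2) as parameters.

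### 2.4 Rational reductions

Take the trapezoid with vertices $(0,0),(a,0),(0,1),(b,1)$, where $a,b\ge1$, with any unimodular triangulation. These threefolds include the smooth toric trees of [BCRR].

The graph is a chain. It has $a$ side legs of weight $\omega$, the height character, and $b$ side legs of weight $-\omega$. The unit flow along the chain comes from $M=\pm\text{height}$. Name the two end legs $\infty$ and $0$ so that the flow with boundary $1_\infty-1_0$ has class $\omega\cdot\mathbf 1$.

For an integer $m>-\min(a,b)$, let $\mathbb T_m$ be the subtorus on which
$$w_\infty=-(a+m)\omega,\qquad w_0=(b+m)\omega .$$
The two conditions are equivalent, because the leg weights sum to zero.

**Theorem B.** *Restrict to $\mathbb T_m$ and put $\theta_e=1$. Multiplied by the factors $\rho\,e^G$ in (2) and by $(-1)^{s(s-1)/2}$, the series*
$$\mathcal D\Big(\mathbf t+s\hbar\omega\mathbf 1+\hbar\sum T_{\ell,d}f_{\ell,d}\Big),\qquad s\in\mathbb Z,$$
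*form a 2-Toda tau function in the times $T_{\infty,d},T_{0,d}$. Its Lax operators satisfy*
$$L_1^{a+m}=\Lambda^mAB^{-1},\qquad L_2^{b+m}=\kappa\,BA^{-1}\Lambda^{-m}.$$
*Here $\Lambda$ is the shift $s\mapsto s+1$, the constant $\kappa$ is a signed Laurent monomial in $Q$, and*
$$A=\Lambda^a+A_{a-1}\Lambda^{a-1}+\dots+A_0,\qquad B=1+B_1\Lambda^{-1}+\dots+B_b\Lambda^{-b}.$$

Rescaling $L_2$ and the times $T_{0,d}$ removes $\kappa$. The result is the $m$-generalized rational reduction of bidegree $(a,b)$ defined in [BCRR, §2.2]. The case $(a,b,m)=(1,1,0)$ is the Ablowitz–Ladik hierarchy, and includes the anti-diagonal conifold.

### 2.5 The obstruction

Let a torus act on a smooth variety $Y$ with finitely many fixed points. Let $K$ now be its field of equivariant parameters, and let $\mathcal D^0_Y$ be the degree-zero descendant potential.

A *KP flow* consists of series $f_1\ne0,f_2,f_3,\ldots\in\bigoplus_v\overline K[[z]]$ and a quadratic form $q(T)$ over $\overline K$ such that
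$$e^{q(T)}\,\mathcal D_Y^0\Big(\mathbf t+\hbar\sum_dT_df_d\Big)$$
is a KP tau function identically in $\mathbf t$. Equations of Toda or multi-component KP type with a $Q$-independent substitution, such as Milanov's, give a KP flow: freeze all components but one and set $Q=0$.

**Theorem C.** *Every KP flow is supported at a single fixed point. After pairs $w,-w$ are deleted from the tangent weights at that point, there remains at most one weight, or three weights with sum zero.*

*In particular, a smooth toric variety of dimension at least two has no KP flow for its full torus. This applies to $\mathbb P^n$ for $n\ge2$.*

## 3. A residue lemma

Let $\Bbbk$ be a field of characteristic zero and let $Z\in\Bbbk[\sigma_1,\sigma_2,\dots][[\hbar]]$. Say that $Z$ *is KP* if it is a KP tau function in the times $\sigma_j/j$. For a linear functional $\mu$ on $\Bbbk[\eta]$ with $\mu(1)=0$, write $Z(\mu)$ for the value at the moments $\sigma_j=\mu(\eta^j)$.

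Fix finitely many distinct points $p_i\in\Bbbk$ and series $\eta_i(y)=p_i+b_iy+\cdots$ with $b_i\ne0$. With $[y^d]$ denoting coefficient extraction, put
$$\mu_i=n_i[y^0]+\sum_d dT_{i,d}[y^d],\qquad \mu_{n,T}(\varphi)=\sum_i\mu_i(\varphi\circ\eta_i),$$
$$J_{ii}(y,y')=\log\frac{\eta_i(y)-\eta_i(y')}{b_i(y-y')},\qquad J_{ij}(y,y')=\log\frac{\eta_i(y)-\eta_j(y')}{p_i-p_j}\quad(i\ne j).$$
Let $\mathcal B(n,T)=\frac12\sum_{i,j}(\mu_i\otimes\mu_j)J_{ij}$. For $|n|=0$, let $\tau_n=e^{\mathcal B(n,T)}Z(\mu_{n,T})$.

**Lemma 1.** *If $Z$ is KP, then*
$$\sum_i b_i^{1-k_i}\prod_{j\ne i}(p_i-p_j)^{-k_j}\,H_i(n,n')=0.\tag{3}$$
*Conversely, if there is only one point and $\tau_0$ is a KP tau function, then $Z$ is KP.*

*Proof.* Let $\mu=\mu_{n,T}$ and $\mu'=\mu_{n',T'}$, with moments $\sigma,\sigma'$, and let $\nu_j=\mu_j-\mu_j'$. Consider
$$\Omega=E(\eta)\,Z(\mu-\mathrm{ev}_\eta)\,Z(\mu'+\mathrm{ev}_\eta)\,d\eta,$$
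$$E(\eta)=\prod_j(\eta-p_j)^{-k_j}\exp\Big(-\sum_{j,d}d\,(T-T')_{j,d}\,[y^d]\log(\eta-\eta_j(y))\Big).$$
The coefficient in $\Omega$ of each monomial in $\hbar,T,T'$ is a rational form with poles only at the $p_i$ and at $\infty$.

At infinity, $E=\eta^{-2}\exp\sum_j(\sigma_j-\sigma_j')/(j\eta^j)$. So $-\operatorname{Res}_\infty\Omega$ is the KP bilinear expression for $Z$, evaluated at $\sigma,\sigma'$. In each order of $\hbar$ it is a polynomial in finitely many moments.

At $p_i$ we have
$$E(\eta_i(y))=(b_iy)^{-k_i}\prod_{j\neq i}(p_i-p_j)^{-k_j}\exp\Big(\sum_d(T-T')_{i,d}\,y^{-d}-\sum_j\nu_jJ_{ij}(y,\cdot)\Big).$$
Also $\mu-\mathrm{ev}_{\eta_i(y)}=\mu_{n-1_i,T-[y]_i}$, and similarly for $\mu'$. Since $\mathcal B$ is quadratic,
$$\mathcal B(n-1_i,T-[y]_i)+\mathcal B(n'+1_i,T'+[y]_i)=\mathcal B(n,T)+\mathcal B(n',T')-\sum_j\nu_jJ_{ij}(y,\cdot)+J_{ii}(y,y).$$
Finally, $e^{J_{ii}(y,y)}=\eta_i'(y)/b_i$. Hence $e^{\mathcal B(n,T)+\mathcal B(n',T')}\operatorname{Res}_{p_i}\Omega$ is the $i$-th term of (3). The residue theorem proves (3).

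For one point $p$, the same computation shows that $\operatorname{Res}_\infty\Omega=0$ if $\tau_0$ is a KP tau function. Set $T_d=0$ for $d>j$. The map $(T_1,\dots,T_j)\mapsto(\sigma_1,\dots,\sigma_j)$ is an affine isomorphism, because it is triangular on the powers of $\eta-p$. The same holds for $T'$. Taking $j$ large in each order of $\hbar$ shows that $Z$ is KP. ∎

## 4. One vertex

Fix $v$ and write $\Delta=\Delta_v$. With $\Lambda_g^\vee(w)=\sum_i(-1)^i\lambda_iw^{g-i}$, define for $s\in K[[z]]$
$$Z_v(s)=\exp\sum_{2g-2+j>0}\frac{(-1)^{g-1}\hbar^{2g-2+j}}{j!}\int_{\overline{\mathcal M}_{g,j}}\prod_{h\in v}\frac{\Lambda_g^\vee(w_h)}{w_h}\ s(\psi_1)\cdots s(\psi_j).\tag{4}$$
Each coefficient of $\hbar$ is a polynomial in finitely many coefficients of $s$. Put
$$P(\eta)=-\frac1\Delta\prod_{h\in v}(\eta-p_h),\qquad V=P(\eta)\,\partial_\eta,\qquad \Xi(\eta)=\sum_{j\ge0}z^j\,V^j\eta .$$
The polynomial $V^j\eta$ has degree $2j+1$.

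For a flag $h$, let $r=w_{h^+}/w_h$. Let $u$ be the Möbius function of $\eta$ with values $0,1,\infty$ at $p_h,p_{h^+},p_{h^-}$. Define $\eta_h(y)$ by $y=u(1-u)^r$.

**Lemma 2.** *For these three points and coordinates, $b_h=\Delta/w_h^2$ and*
$$\Xi(\eta_h(y))=p_h+\sum_d f_{h,d}|_v\,\frac{y^d}{d}.$$
*Moreover, $\mathcal B(n,T)=G_v(n,T)$ whenever $|n|=0$.*

*Proof.* The forms $d\eta/P$ and $w_h\,d\log y$ have only simple poles, with residue $w_i$ at each $p_i$. So they are equal, and $V=w_h^{-1}y\partial_y$.

Lagrange inversion gives $-\log(1-u)=\sum_d w_hC_{h,d}\,y^d/d$. Since $1-u$ is proportional to $(\eta-p_{h^+})/(\eta-p_{h^-})$, we have $V\log(1-u)=-w_h(\eta-p_h)/\Delta$. Therefore
$$\eta_h(y)=p_h+\frac{\Delta}{w_h}\sum_dC_{h,d}\,y^d.\tag{5}$$
This gives $b_h$, and applying $\sum z^jV^j$ gives the formula for $\Xi$.

We compare $\mathcal B$ and $G_v$ term by term. There is no term quadratic in $n$, because $J_{hi}(0,0)=0$.

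Since $\sum p_i=0$ and $|n|=0$,
$$V\sum_in_i\log(\eta-p_i)=-\frac{\eta}{\Delta}\sum_in_ip_i+\text{const}.$$
By (5), $d\,[y^d]\sum_in_iJ_{hi}(y,0)=-C_{h,d}\sum_in_ip_i$. This is the first term of $G_v$.

Finally, with $V'$ acting on $\eta'$,
$$(V+V')\log(\eta-\eta')=-\frac1\Delta(\eta^2+\eta\eta'+\eta'^2+\text{const}),$$
and $(y\partial_y+y'\partial_{y'})\log(y-y')=1$. Comparing coefficients of $y^dy'^{d'}$ for $d,d'\ge1$ gives
$$\Big(\frac d{w_h}+\frac{d'}{w_i}\Big)[y^dy'^{d'}]J_{hi}=-\frac{\Delta\,C_{h,d}C_{i,d'}}{w_hw_i}.$$
This is the second term of $G_v$. ∎

We now use the Mariño–Vafa formula [LLZ]. In our notation, when $T$ is supported on one flag $h$, it reads
$$e^{G_v(0,T)-\hbar^{-1}\sum_d C_{h,d}w_hT_{h,d}/d}\,\frac{Z_v(\sum_dT_{h,d}f_{h,d})}{Z_v(0)}=\sum_\lambda\frac{e^{-(r+1/2)\hbar\,\mathrm{cont}(\lambda)}\ s_\lambda(T_h)}{\prod_{\square\in\lambda}\big(-2\sinh(\hbar\,\mathrm{hook}(\square)/2)\big)}.$$
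Here $\mathrm{cont}(\lambda)$ is the sum of the contents, and $s_\lambda$ is the Schur function with power sums $dT_{h,d}$. The right side is a KP tau function [Z].

**Proposition 3.** *The function $Z(\mu)=Z_v(\mu(\Xi))$ is KP. For any linear form $l_v(T)$ independent of $n$, the series*
$$\tau^v_n(T)=e^{l_v(T)+G_v(n,T)}\,Z_v\Big(\hbar^{-1}\mathbf t|_v+\sum_{h\in v}n_hp_h+\sum_{h\in v,\,d}T_{h,d}f_{h,d}\Big),\qquad |n|=0,$$
*satisfy*
$$\sum_{h\in v}(-1)^{k_{h^-}}H_h(n,n')=0.\tag{6}$$

*Proof.* The first claim follows from the Mariño–Vafa formula, Lemma 2, and the converse part of Lemma 1.

The polynomials $V^j\eta$ have distinct positive degrees, so every series $s(z)$ equals $\mu_0(\Xi)$ for some $\mu_0$ with $\mu_0(1)=0$. Thus $Z_v(s+\mu(\Xi))$ is a translate of $Z$, and is KP identically in $s$. Apply Lemmas 1 and 2 to it, and then put $s=\mathbf t|_v/\hbar$.

It remains to compute the coefficient of $H_h$ in (3). Label $h,h^+,h^-$ by $1,2,3$. Using $k_1+k_2+k_3=2$, the coefficient is
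$$\Big(\frac{w_2w_3}{w_1}\Big)^{1-k_1}w_3^{-k_2}(-w_2)^{-k_3}=(-1)^{k_3}\prod_{i=1}^3w_i^{k_i-1}.$$
The last product is the same for all three flags, so (6) follows. ∎

**Remark (relation with $\mathbb P^1$, not used below).** Give the conifold the weights $(\nu,R,-\nu-R)$ at $v$, where $w_h=\nu$ is along the compact edge. As $R\to\infty$ with $\hbar R$ and $-R^2Q$ fixed, its potential tends to that of $\mathbb P^1$, and the two legs at $v$ collide. In the coordinate $\lambda$ given by $\eta-p_h=R\lambda/(\lambda-\nu)$,
$$\frac{\Xi-p_h}{R}\longrightarrow\sum_{j\ge0}\lambda^{-j}\,\nu(\nu+z)\cdots(\nu+(j-1)z).$$
Up to sign, this is the annihilation part of the exponent of Milanov's vertex operator $\Gamma^{\chi_0}$.

## 5. Proof of Theorem A

### 5.1 Localization

The virtual localization formula [GP], written out for toric varieties in [L], expresses $\log\mathcal D$ as a sum over connected graphs. Stable vertices contribute the integrals in (4). An edge of degree $d$ over $e=\{h,h'\}$ contributes the insertions $[v]/(w_h/d-z)$ and $[v']/(w_{h'}/d-z)$ at its ends. It also contributes the factor
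$$\frac{Q_e^d}{d}\,\frac{\mathrm{Eu}(H^1(f^*TX))}{\mathrm{Eu}(H^0(f^*TX)^{\rm mov})},\tag{7}$$
where $f$ is the $d$-fold cover.

To evaluate (7), put $u=w_h/d$, $x=w_{h^+}/u$ and $x'=x-d\delta$. The tangent bundle of the edge contributes $(-1)^d/(d!^2u^{2d})$. The two normal line bundles contribute
$$u^{2d-2}\,\frac{\prod_{j=1}^{2d+d\delta-1}(j-d-x)}{\prod_{j=0}^{d\delta}(x-j)}=(-1)^{d\delta-1}u^{2d-2}\prod_{j=1}^{d-1}(x+j)(x'-j).$$
Products over reversed ranges are read by the usual rule $\prod_{j=i}^{i'}=1/\prod_{j=i'+1}^{i-1}$. Since $d\,w_{h'^+}/w_{h'}=x'-d$, the factor (7) equals $q_e^dC_{h,d}C_{h',d}/d$. So the edge contributes $q_e^d\,f_{h,d}\otimes f_{h',d}/d$ in total.

Unstable vertices occur only at the ends of edges. They contribute
$$\langle f_{h,d}\rangle_{0,1}=C_{h,d}\,w_h/d,\qquad\langle f_{h,d},s\rangle_{0,2}=C_{h,d}\,s(-w_h/d).$$
With their powers of $\hbar$, these give the terms of $G_v$ that involve a compact edge, together with
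$$l_v(T)=-\hbar^{-1}\sum_{h\in v\text{ not a leg}}\ \sum_dC_{h,d}\big(w_h/d+\mathbf t|_v(-w_h/d)\big)T_{h,d}.$$

Use this $l_v$ in Proposition 3. Put $\mathcal T_n=\prod_v\tau^v_n$, which is defined whenever $n$ sums to zero at each vertex. Let $\mathcal C$ be the operator
$$\exp\Big(-\sum_{e=\{h,h'\}}\sum_d\frac{q_e^d}{d}\,\frac{\partial^2}{\partial T_{h,d}\,\partial T_{h',d}}\Big),$$
followed by setting the times of all compact edges to zero. The minus sign is $\epsilon^2/\hbar^2$. By Wick's formula, the graph sum says that for every flow $n$,
$$\mathcal C\,\mathcal T_n=e^{G(n,T)}\,\mathcal D\Big(\mathbf t+\hbar c(n)+\hbar\sum T_{\ell,d}f_{\ell,d}\Big).\tag{8}$$

### 5.2 Cancellation along compact edges

For $e=\{h,h'\}$ and any series $F$,
$$\mathcal C\,\Gamma_h^\pm(y)F=\mathcal C\,F\big(T\mp[y]_h\mp[q_e/y]_{h'}\big)=\mathcal C\,\Gamma_{h'}^\pm(q_e/y)F.\tag{9}$$
Indeed, under $\mathcal C$ multiplication by $T_{h,d}$ acts as $-(q_e^d/d)\,\partial/\partial T_{h',d}$. The expressions in (9) are power series in $y$ and $q_e/y$, so their products are well defined.

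Fix $\alpha,\alpha'$ with $|\alpha|=1$ and $|\alpha'|=-1$. Let $S_v$ be the set of pairs $(n,n')$ of integer functions on the flags such that:

* both sum to zero on each compact edge;
* their values on the legs are $\alpha$ and $\alpha'$;
* their sums at $v$ are $1$ and $-1$, and their sums at the other vertices are $0$.

For such a pair, $k=n-n'$ is a flow modulo $2$. It therefore comes from a function $M$ on the faces with values in $\mathbb Z/2$, which we normalize to vanish on the left of leg $1$. Write $M_h$ for its value on the left of $h$. Then, modulo $2$,
$$k_{h^-}\equiv M_h+\sum_{i\in v}M_i,\qquad M_h+M_{h'}\equiv k_h,\qquad M_\ell\equiv k_1+\dots+k_{\ell-1}.\tag{10}$$

For $h\in v$ put
$$\widehat H_h(n,n')=[y^{k_h-1}]\ \mathcal C\Gamma_h^+(y)\mathcal T_{n-1_h}\otimes\mathcal C\Gamma_h^-(y)\mathcal T_{n'+1_h}.$$
By (6) and the first congruence in (10), $\sum_{h\in v}(-1)^{M_h}\widehat H_h=0$. Hence
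$$\sum_v\sum_{(n,n')\in S_v}\sum_{h\in v}(-1)^{M_h}\rho(n)\rho(n')\,\widehat H_h(n,n')=0.\tag{11}$$
This sum converges $Q$-adically.

Let $e=\{h,h'\}$ join $v$ to $v'$, with $n_e=n_h$. The map
$$(n,n')\mapsto(\tilde n,\tilde n')=(n-1_h+1_{h'},\ n'+1_h-1_{h'})$$
is a bijection $S_v\to S_{v'}$. It preserves $k$ modulo $2$, and hence $M$. We have $n-1_h=\tilde n-1_{h'}$, $n'+1_h=\tilde n'+1_{h'}$ and $\tilde k_{h'}=2-k_h$. So (9) and the definition of $\rho$ give
$$\widehat H_h(n,n')=q_e^{1-k_h}\widehat H_{h'}(\tilde n,\tilde n'),\qquad \rho(n)\rho(n')=(-q_e)^{k_h-1}\rho(\tilde n)\rho(\tilde n').$$
By the second congruence in (10), the terms of $h$ and $h'$ in (11) cancel.

Only the legs remain. For a leg $\ell$ at $v$, the map $(n,n')\mapsto(n-1_\ell,n'+1_\ell)$ identifies $S_v$ with the pairs of flows with boundaries $\alpha-1_\ell$ and $\alpha'+1_\ell$. By (8) and the third congruence in (10), equation (11) is now exactly (1) for the series (2).

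### 5.3 Specialization

Let $\mathbb T'$ be a one-dimensional subtorus on which no leg weight vanishes. It suffices to show that the coefficients of (8) are regular along $\operatorname{Lie}\mathbb T'\setminus0$.

If no weight at $v$ vanishes on $\mathbb T'$, then $\tau^v_n$ is regular. Indeed $G_v=\mathcal B$ by Lemma 2, and the only denominators in the $J_{hi}$ are the weights at $v$.

Otherwise a weight vanishes on a compact edge $e=\{h,h'\}$. Any two weights at a vertex span the character lattice, so the other four weights at the ends of $e$ do not vanish. In particular, such edges are pairwise disjoint.

Perform the part of $\mathcal C$ belonging to $e$ first. By §5.1, the result is the potential of the total space of the normal bundle of $e$, times the unstable terms of the four other flags $i$.

The torus $\mathbb T'$ acts trivially on the zero section and with nonzero weights on the fibres. So the twisting Euler classes and the classes $w_i/d-\psi$ are invertible near $\operatorname{Lie}\mathbb T'\setminus0$. The integrals over the proper spaces $\overline{\mathcal M}_{g,j}(\mathbb P^1,d)$ are therefore regular.

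In the unstable terms, a denominator $w_i/d+w_{i'}/d'$ vanishes on $\mathbb T'$ only if $i\ne i'$ and $d=d'$. It then equals $\pm w_h/d$ and cancels against the factor $\Delta$. The remaining contractions introduce no denominators. ∎

## 6. Proof of Theorem B

Theorem A applies to $\mathbb T_m$. Freezing the side legs gives the 2-Toda statement, so it remains to prove the factorization.

Let $\mathcal R$ be the ring of power series in $T$ over the fraction field of the coefficient ring. The graph is a tree, so each sum (2) has one term, and each $\tau_\alpha$ is a unit of $\mathcal R$.

**Periodicity.** On $\mathbb T_m$ the integers $n^0_h=w_h/\omega$ form a flow. The weight $w_h$ is a primitive normal to the side of the triangulation dual to $h$. So $n^0$ comes from the linear function $M=\pm\det(\varpi,\cdot)$, where $\varpi$ is a primitive cocharacter of $\mathbb T_m$. For linear $M$, the class $\sum M(D)[D]$ is the character $M$ times the unit. This character vanishes on $\mathbb T_m$, so $c(n^0)=0$ there.

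The boundary of $n^0$ is
$$\alpha^0=-(a+m)1_\infty+(b+m)1_0+1_+-1_-,$$
where $1_\pm$ is the sum of the basis vectors of the side legs of weight $\pm\omega$. Only $\rho$ changes under $n\mapsto n-n^0$, and its exponents are quadratic in $\alpha$. Hence
$$\tau_{\alpha-\alpha^0}=\chi\prod_\ell\chi_\ell^{\alpha_\ell}\cdot\tau_\alpha\tag{12}$$
for signed Laurent monomials $\chi,\chi_\ell$ in $Q$ that do not depend on $\alpha$.

**Wave functions.** Let $E_\ell=\exp\sum_dT_{\ell,d}y^{-d}$. Let $W$ be the $\mathcal R$-module of vectors $\Phi=(\Phi^\ell)$, with $\Phi^\ell\in E_\ell\,\mathcal R((y))$, such that
$$\sum_\ell(-1)^{\alpha'_1+\dots+\alpha'_{\ell-1}}\operatorname{Res}\,\Phi^\ell\,y^{\alpha'_\ell}\,\Gamma_\ell^-(y)\tau_{\alpha'+1_\ell}\,dy=0\qquad\text{whenever }|\alpha'|=-1 .$$
Let $W(\alpha)\subset W$ consist of the vectors for which each $E_\ell^{-1}\Phi^\ell$ has pole order at most $\alpha_\ell$. For $|\alpha|=1$, Theorem A at $T'=T$ says that
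$$\Big((-1)^{\alpha_1+\dots+\alpha_{\ell-1}}\,y^{-\alpha_\ell}\,\Gamma_\ell^+(y)\tau_{\alpha-1_\ell}\Big)_\ell\in W(\alpha).$$
All leading coefficients of this vector are units. Divide it by its leading coefficient at the leg $\infty$, and call the result $\Phi_\alpha$.

We claim that $W(\alpha)=0$ if $|\alpha|=0$. Suppose $\Phi\in W(\alpha)$ has $\Phi^j\ne0$. Lower $\alpha_j$ to the exact pole order and raise another entry, keeping $|\alpha|=0$. In the condition for $\alpha'=\alpha-1_j$, only the $j$-th term has a residue. That residue is $\pm\tau_\alpha$ times the leading coefficient of $\Phi^j$, a contradiction.

Now let $|\alpha|=j+1\geq 1$. Removing the leading coefficient at $\infty$ repeatedly, $j+1$ times in all, and applying the claim shows that
$$W(\alpha)\text{ is spanned by }\Phi_{\alpha-i1_\infty-(j-i)1_0},\qquad 0\le i\le j.\tag{13}$$

**Factorization.** Put $\alpha(s)=(s+1)1_\infty-s1_0$ and $\hat\alpha(s)=\alpha(s)+1_--b1_0$. Write $\Psi_s=\Phi_{\alpha(s)}$ and $\hat\Psi_s=\Phi_{\hat\alpha(s)}$. Up to factors independent of $s$ and $T$, the components $\Psi^\infty,\Psi^0$ are the two Toda wave functions. The Lax operators are defined by
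$$L_1\Psi^\infty=y^{-1}\Psi^\infty,\qquad L_2\Psi^0=y^{-1}\Psi^0 .$$

We have
$$\alpha(s)=\hat\alpha(s)+b1_0-1_-,\qquad \alpha(s)-\alpha^0=\hat\alpha(s+m+a)+a1_0-1_+ .$$
Apply (13) to $W(\hat\alpha(s)+b1_0)$ and to $W(\hat\alpha(s+m+a)+a1_0)$. This gives
$$\Psi_s=(B\hat\Psi)_s,\qquad \Phi_{\alpha(s)-\alpha^0}=(\Lambda^mA\hat\Psi)_s ,$$
with $A$ and $B$ of the stated form. The normalization at $\infty$ makes their top coefficients equal to $1$. Comparing leading terms at the leg $0$ shows that $A_0$ is a unit, so $A$ is invertible as a series in $\Lambda$.

By (12), with $\kappa=\pm\chi_\infty/\chi_0$,
$$\Phi^\infty_{\alpha(s)-\alpha^0}=y^{-(a+m)}\Psi_s^\infty,\qquad \Phi^0_{\alpha(s)-\alpha^0}=\kappa\,y^{b+m}\Psi_s^0 .$$
So $L_1^{a+m}B-\Lambda^mA$ annihilates $\hat\Psi^\infty$, and $L_2^{b+m}\Lambda^mA-\kappa B$ annihilates $\hat\Psi^0$. The first is a Laurent series in $\Lambda^{-1}$ and the second is a Laurent series in $\Lambda$. Comparing leading powers of $y$ shows that both vanish. ∎

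## 7. Proof of Theorem C

The potential $\mathcal D^0_Y$ is a product over the fixed points. At a point with weights $w_i$ and $\Delta=\prod w_i$, Mumford's relations give
$$\prod_i\frac{\Lambda_g^\vee(w_i)}{w_i}=\Delta^{g-1}\exp\Big(-\sum_{j\ge1}(2j-2)!\,\pi_j\,\mathrm{ch}_{2j-1}\Big),\qquad \pi_j=\sum_iw_i^{1-2j}.$$
Let $\langle\cdots\rangle_g$ denote integrals of $\psi$-classes against this exponential. At each fixed point, put $\varepsilon=\hbar\sqrt{-\Delta}$ and divide the $f_d$ by $\sqrt{-\Delta}$. The analogue of (4) becomes
$$Z_v(s)=\exp\sum_{2g-2+j>0}\frac{\varepsilon^{2g-2+j}}{j!}\langle s,\dots,s\rangle_g .$$

### Step 1. Genus zero forces a cubic vector field

Set $\mathbf t|_v=u_v$, a formal variable constant in $z$. For $s=\sum s_jz^j$ put
$$\hat s(u)=\sum_j s_j\frac{u^j}{j!},\qquad s^u=\sum_jz^j\,\partial_u^j\hat s .$$
By the string equation, the background $u$ replaces each insertion $s$ in a stable correlator by $s^u$. The genus-zero two-point function becomes $\int_0^u\hat s_1\hat s_2\,du$.

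Up to a constant and the exponential of a linear form, the given tau function is thus
$$e^{q_u(T)}\prod_vZ_v\Big(\sum_dT_df^{u_v}_{d,v}\Big),\tag{14}$$
where $q_u$ is quadratic. Write $q(y,y')=\sum_{d,d'}\frac{y^dy'^{d'}}{dd'}\,\partial_{T_d}\partial_{T_{d'}}q$, and likewise for $q_u$. Then
$$q_u(y,y')=q(y,y')+\sum_v\int_0^{u_v}\eta_v(y)\eta_v(y')\,du_v,\qquad \eta_v(y)=\sum_d\hat f_{d,v}(u_v)\frac{y^d}{d}.$$

Setting $\hbar=0$ in (14) shows that $e^{q_u}$ is a KP tau function. Its differential Fay identity [TT] reads
$$e^{q_u(y,y')}=\frac{\chi(y)-\chi(y')}{y^{-1}-y'^{-1}},\qquad \chi(y)=y^{-1}-\partial_{y'}q_u(y,0).\tag{15}$$
Let $b_v=\hat f_{1,v}$, so that $\partial_{u_v}\chi=-b_v\eta_v$. The logarithmic derivative of (15) in $u_v$ gives
$$\eta_v(y)\eta_v(y')\big(\chi(y)-\chi(y')\big)=-b_v\big(\eta_v(y)-\eta_v(y')\big).$$

If $b_v=0$, then $\eta_v=0$. If $b_v\neq0$, then
$$\chi(y)-\chi(y')=b_v/\eta_v(y)-b_v/\eta_v(y'),$$
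which depends on $u_v$ alone. Differentiating in another variable $u_{v'}$ then gives $b_{v'}=0$. So the flow is supported at exactly one fixed point.

Drop the index $v$ and work over $\Bbbk=\overline K((u))$. Now $\chi=b/\eta+c(u)$, which has two consequences.

First, by (15), $q_u(y,y')$ consists of the mixed terms of $\log\frac{\eta(y)-\eta(y')}{b(y-y')}$. Thus $q_u(T)=\mathcal B(0,T)$ in the notation of §3.

Second, $\partial_u\chi=-b\eta$ gives $\partial_u\eta=\eta^3+(c'/b)\eta^2+(b'/b)\eta$. After adding $c'/(3b)$ to $\eta$, this becomes
$$\partial_u\eta=\eta^3+\beta\eta+\gamma,\qquad\beta,\gamma\in\Bbbk .$$

Define polynomials $\xi_j\in\Bbbk[\eta]$ by
$$\xi_0=\eta,\qquad \xi_{j+1}=\big(\partial_u+(\eta^3+\beta\eta+\gamma)\partial_\eta\big)\xi_j,$$
and put $\Xi=\sum_j\xi_jz^j$. Then $\sum T_df_d^u=\mu_{0,T}(\Xi)$. By (14) and the converse part of Lemma 1, $Z_v(\mu(\Xi))$ is KP.

### Step 2. The cubic determines the Hodge class

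The logarithm $F$ of a KP tau function satisfies $F_{1111}+6F_{11}^2+3F_{22}-4F_{13}=0$. Here the derivative in $\sigma_j/j$ inserts $\phi_j=j\,[\eta^j]\Xi$.

Since $\mu\mapsto\mu(\Xi)$ is onto, the equation holds at every argument $s$ of $Z_v$. For $g\ge1$, differentiate it at $s=0$ in the direction $z^g$ and take the coefficient of $\varepsilon^{2g+1}$:
$$\langle\phi_1,\phi_1,\phi_1,\phi_1,z^g\rangle_{g-1}+12\sum_{i=1}^{g}\langle\phi_1,\phi_1\rangle_i\langle\phi_1,\phi_1,z^g\rangle_{g-i}+3\langle\phi_2,\phi_2,z^g\rangle_g=4\langle\phi_1,\phi_3,z^g\rangle_g.\tag{16}$$

Give $\partial_u^i\beta$, $\partial_u^i\gamma$ and $\pi_j$ the degrees $2i+2$, $2i+3$ and $4j-2$. The coefficient of $z^i$ in $\phi_j$ then has degree $2i+1-j$. By the dimension of $\overline{\mathcal M}_{g,j}$, equation (16) is a universal homogeneous polynomial relation of degree $4g-2$.

So $\pi_g$ occurs linearly in (16), with a constant coefficient. We compute it at $\beta=\gamma=0$, where $(\phi_1,\phi_2,\phi_3)=(1,0,3z)$. The class $\mathrm{ch}_{2g-1}$ vanishes in genus less than $g$, and $\langle1,1,z^g\rangle_0=0$. Hence only the right side contributes.

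By the dilaton and string equations, the right side is $24g\,\langle z^{g-1}\rangle_g$. Its coefficient of $\pi_g$ is nonzero, because [F]
$$(2g-1)!\,\mathrm{ch}_{2g-1}=(-1)^{g-1}\lambda_g\lambda_{g-1},\qquad\int_{\overline{\mathcal M}_{g,1}}\psi^{g-1}\lambda_g\lambda_{g-1}=\frac{|B_{2g}|}{2^{2g-1}(2g-1)!!\,2g},$$
where $B_{2g}$ is the Bernoulli number.

By induction, $\pi_g=\Pi_g(\beta,\gamma,\beta',\gamma',\dots)$ for universal polynomials $\Pi_g$, homogeneous of degree $4g-2$.

### Step 3. Comparison with the Calabi–Yau vertex

By Proposition 3, Step 2 also applies to the vertex of §4. Rescaling $\eta$ by $\sqrt{-\Delta}$ turns $V$ into $(\eta^3+\beta\eta+\gamma)\partial_\eta$, with constant $\beta,\gamma$ and roots $p_h/\sqrt{-\Delta}$.

Let $x_1,x_2,x_3$ be the reciprocals of its three weights. Computing the linear coefficient and the discriminant of the cubic gives
$$x_1+x_2+x_3=-3\beta,\qquad x_1x_2+x_2x_3+x_3x_1=0,\qquad x_1x_2x_3=4\beta^3+27\gamma^2.\tag{17}$$
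These $\beta,\gamma$ are algebraically independent. Hence $\Pi_g(\beta,\gamma,0,0,\dots)=\sum_i x_i^{2g-1}$ identically, with the $x_i$ defined by (17). By homogeneity,
$$\Pi_1=-3\beta,\qquad\Pi_2=81\gamma^2-15\beta^3+c_1\beta\beta'+c_2\beta''$$
for some constants $c_1,c_2$.

Return to $Y$. The $\pi_g$ do not depend on $u$. So the formula for $\Pi_1$ shows that $\beta$ is constant, and the formula for $\Pi_2$ then shows that $\gamma$ is constant. Therefore $\sum_iw_i^{1-2g}=\sum_i x_i^{2g-1}$ for all $g$. Equivalently,
$$\prod_i\frac{1+\zeta/w_i}{1-\zeta/w_i}=\prod_{i=1}^3\frac{1+\zeta x_i}{1-\zeta x_i}.$$
After deleting opposite pairs, the $1/w_i$ are thus the nonzero $x_i$. By the middle equation of (17), either at most one $x_i$ is nonzero, or all three are nonzero and their reciprocals sum to zero.

For the full torus of a smooth toric variety, the weights at a fixed point are linearly independent. The condition then forces dimension at most one. ∎
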